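\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\HH}{\mathbf{H}}
\newcommand{\Ot}{\widetilde{O}}
\newcommand{\eps}{\epsilon}
\newcommand{\fmax}{f_{\max}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\sm}{\operatorname{sm}}
\newcommand{\reg}{\operatorname{reg}}
\newcommand{\Tmd}{\mathcal{T}_{\mathrm{md}}}
\newcommand{\Tev}{\mathcal{T}_{\mathrm{eval}}}

\title{Game, Set, Match: Optimal Evaluation Complexity for the\\
Maximum of Smooth Functions, and Faster Matrix Games}
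\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine, up to polylogarithmic factors, the number of function and gradient
evaluations needed to minimize the maximum of $n$ smooth convex functions over a
Euclidean or simplex domain. For $1$-Lipschitz, $1$-smooth functions in high dimension,
the answer is $\widetilde\Theta(n\eps^{-1/3}+\sqrt{n/\eps})$ for every $n$. This improves
the bound $\Ot(n\eps^{-1/3}+\eps^{-2})$ of Carmon, Jambulapati, Jin and Sidford. In
dimension $d$, our algorithm spends $\Ot(d)$ time per evaluation and $\Ot(d\sqrt n/\eps)$
further time. It therefore finds an $\eps$-optimal primal strategy of a matrix game in time
$\Ot(nd+d\sqrt n/\eps)$. For $\eps\ge1/\sqrt n$ this is nearly linear in the size of the
matrix.

The algorithm has three parts: (1) a dual update, based on a potential with a logarithmic
tail, whose weights change significantly only $\Ot(n)$ times per phase; (2) a data structure
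that locates these changes; and (3) a variance-reduced ball acceleration scheme whose dual
weights depend only on stored linearizations.
\end{abstract}

\section{Introduction}

We study the problem
\begin{equation}\label{eq:problem}
\operatorname*{minimize}_{x\in\X}\ \Big\{\fmax(x):=\max_{i\in[n]}f_i(x)\Big\},
\end{equation}
where $\X\subset\R^d$ is a compact convex set of radius $R$, and each $f_i$ is convex,
$L_f$-Lipschitz and $L_g$-smooth. The two main examples are subsets of the Euclidean ball
with the $\ell_2$ norm and subsets of the simplex with the $\ell_1$ norm. When
$f_i(x)=a_i^\top x$, problem~\eqref{eq:problem} is a \emph{matrix game}; this covers
zero-sum games and hard-margin support vector machines. For a target accuracy $\eps$, the
difficulty of the problem is described by
\[
\kappa:=L_gR^2/\eps\qquad\text{and}\qquad\Lambda:=L_fR/\eps .
\]

Carmon, Jambulapati, Jin and Sidford~\cite{CJJS24} solve~\eqref{eq:problem} with
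$\Ot(n\kappa^{1/3}+\Lambda^2)$ evaluations when $1\le\kappa\le\Lambda^2$. Their result
leaves two gaps. First, the Euclidean lower bound~\cite{CJJS21} is
$\Omega(n\kappa^{1/3}+\sqrt{n\kappa})$, which their method meets only for large $n$. For
$L_f=L_g=R=1$ it needs $n\gtrsim\eps^{-5/3}$. Second, their runtime contains a term of at
least $n(d\Lambda)^{2/3}$. This term is present even for matrix games, and it comes from
maintaining a sampling distribution over the $n$ functions.

We close the first gap and remove the term responsible for the second. A single algorithm
(Theorem~\ref{thm:main}) uses
\[
\Ot\big(n+n\kappa^{1/3}+\sqrt{n\kappa}\big)\ \text{evaluations},
\]
and on the ball or the simplex it takes $\Ot(d)$ time per evaluation plus
$\Ot(d\sqrt n\,\Lambda)$ time. The evaluation count matches the lower bound
of~\cite{CJJS21} for all $n$ and all $1\le\kappa\le\Lambda^2$. We also prove a matching
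lower bound in the simplex setting (Theorem~\ref{thm:lower}). Tables~\ref{tab:general}
and~\ref{tab:games} compare these bounds with earlier ones.

\begin{table}[h]
\centering
\begin{tabular}{@{}llll@{}}
\toprule
Method & Evaluations & Additional time & Simplex?\\ \midrule
AGD on softmax \cite{Nes05} & $n\Lambda$ & -- & yes\\
Thinking inside the ball \cite{CJJS21} & $n\Lambda^{2/3}+\sqrt n\,\Lambda$ & -- & no\\
AGD on linearization \cite{Nes18,CJJS21} & $n\sqrt\kappa$ & $\sqrt{nd(n+d)\kappa}\,\Lambda$ & no\\
Carmon et al.\ \cite{CJJS24} & $n\kappa^{1/3}+\Lambda^2$ & $n\Lambda^2\kappa^{-2/3}$ & yes\\
\textbf{Theorem~\ref{thm:main}} & $n\kappa^{1/3}+\sqrt{n\kappa}$ & $d\sqrt n\,\Lambda$ & yes\\ \midrule
Lower bound \cite{CJJS21} & $n\kappa^{1/3}+\sqrt{n\kappa}$ & & no\\
\textbf{Lower bound, Theorem~\ref{thm:lower}} & $n\kappa^{1/3}+\sqrt{n\kappa}$ & & yes\\ \bottomrule
\end{tabular}
\caption{\label{tab:general}Bounds for~\eqref{eq:problem} when $1\le\kappa\le\Lambda^2$, up
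to polylogarithmic factors. Additional time is time beyond $d$ per evaluation. Since
$\sqrt n\,\Lambda\le n+\Lambda^2$, our total time is never larger than that
of~\cite{CJJS24}.}
\end{table}

\begin{table}[h]
\centering
\begin{tabular}{@{}lll@{}}
\toprule
Method & Runtime & At $\eps=1/\sqrt n$\\ \midrule
Stochastic primal-dual \cite{GK95,CHW12} & $n\eps^{-2}$ & $n^2$\\
Exact gradients \cite{Nem04,Nes05} & $nd\eps^{-1}$ & $n^{3/2}d$\\
Variance reduction \cite{CJST19} & $nd+n\sqrt d\,\eps^{-1}$ & $n^{3/2}d^{1/2}$\\
Carmon et al.\ \cite{CJJS24} & $nd+n(d/\eps)^{2/3}+d\eps^{-2}$ & $n^{4/3}d^{2/3}$\\
Interior point, $\ell_1$ setting \cite{BLL21} & $nd+d^{5/2}$ & $nd+d^{5/2}$\\
\textbf{Corollary~\ref{cor:games}} & $nd+d\sqrt n\,\eps^{-1}$ & $nd$\\ \bottomrule
\end{tabular}
\caption{\label{tab:games}Time to find an $\eps$-optimal $x$ in a dense matrix game with
$n\ge d$ and $\|a_i\|_*\le1$, up to polylogarithmic factors. For $\eps\le1/\sqrt d$, our
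bound is at most that of every first-order method listed.}
\end{table}

The same algorithm finds a $(1+\eps)$-approximate minimum enclosing ball in time
$\Ot(nd+d\sqrt{n/\eps})$. Earlier bounds are $\Ot(nd+n\sqrt{d/\eps})$~\cite{ALY16} and
$\Ot(nd+nd^{2/3}\eps^{-1/3}+d/\eps)$~\cite{CJJS24}.

Some questions remain. We do not prove that the runtime term $d\sqrt n/\eps$ is optimal, and
we leave open whether it can be replaced by $d^{3/2}/\eps$ when $n\gg d$. As
in~\cite{CJJS24}, we compute only a primal solution. We have not tried to reduce the
logarithmic factors.

\paragraph{Paper organization.}
Section~\ref{sec:overview} explains the ideas and Section~\ref{sec:notation} fixes notation.
Section~\ref{sec:dual} analyzes the dual update, and Section~\ref{sec:ds} shows how to
maintain its weights. Section~\ref{sec:accel} presents the algorithm for a normalized
feasibility problem. Section~\ref{sec:runtime} derives the main theorem and its corollaries.
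Section~\ref{sec:lower} proves the lower bound.

\subsection{Related work}

\paragraph{Ball acceleration.}
Acceleration with small balls originates in~\cite{CJJ20} and was applied
to~\eqref{eq:problem} in~\cite{CJJS21,ACJJS21}. From~\cite{CJJS24} we take the form of the
outer loop and the idea of using balls on which each $f_i$ is nearly linear. We do not use
their ball oracle or their data structure.

\paragraph{Variance reduction.}
Our inner loop uses the negative momentum of Katyusha~\cite{All17}, doubling phases in the
spirit of~\cite{AY16}, and optimistic steps~\cite{RS13}. Estimating the change in the dual
weights relative to a reference point follows~\cite{CJST19}.

\paragraph{Matrix-vector complexity of games.}
Karmarkar, O'Carroll and Sidford~\cite{KOS26} solve matrix games with $\Ot(\eps^{-2/3})$
matrix-vector products, which is optimal in that model~\cite{KS,WF26}. In~\cite{KOS26b} they
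study the work and depth of such methods for $\ell_2$-$\ell_1$ games. For a dense matrix these
products cost $nd\eps^{-2/3}$, which is at least our runtime whenever $n\ge\eps^{-2/3}$. Our
method lies outside that model because it reads and sketches individual rows. The prox
multi-point method of~\cite{KOS26} regularizes toward several points and uses a dyadic
decomposition to control total movement. The update in Section~\ref{sec:dual} is a one-player
variant of that idea.

\paragraph{Data structures.}
Interior point methods such as~\cite{BLSS20,BLL21} use heavy-hitter sketches over dyadic time
intervals to detect large relative changes in slacks. Section~\ref{sec:ds} adapts this
technique. What is new is the proof that a first-order method can be made stable enough for
it to apply.

\section{Technical overview}\label{sec:overview}

This section is informal and ignores logarithmic factors.

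\subsection{Preliminaries}
Searching over the optimal value reduces~\eqref{eq:problem} to a feasibility problem: given
that $f(u)\le0$ for some $u$, find $x$ with $f(x)\lesssim\eps$. We maintain a point $x$, a
weight $A$ and a vector $U\approx Af(x)$. We keep a potential $\Phi(U)$ bounded while $A$
grows, and the gradient of $\Phi$ supplies the dual weights. The growth takes $K$ rounds, and
the queries of one round lie in a ball of radius $RK^{-3/2}$. If $K\ge\kappa^{1/3}$, every
$f_i$ is within $\eps$ of its linearization on that ball.

\subsection{Using fewer evaluations}
The method of~\cite{CJJS24} samples from the exact softmax distribution, so each of its
$\Lambda^2$ steps costs an evaluation. Direct variance reduction does not reach
$\sqrt{n\kappa}$, because the softmax has smoothness $L_f^2/\eps$ however small $L_g$ is.

We instead compute the dual weights from a stored linearization. The linearization error
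enters $U$ only when a phase ends, and negative momentum pays for this delay. The primal
gradient then has two parts. The linear part needs no evaluations. The correction has variance
governed by $L_g$ alone, and $n$ samples of it per phase suffice once $K\ge\sqrt{\kappa/n}$.

\subsection{Updating fewer weights}
Every step samples from $n$ dual weights. We recompute a weight only when it has changed
significantly, and two choices make this rare. First, $\Phi$ behaves like a logarithmic
barrier on slack constraints. A constant-factor change in any weight, even a tiny weight,
then contributes $\Omega(1/n)$ to the Bregman divergence of $\Phi$. Second, the dual iterate
is pulled toward its own averages at all dyadic time scales. This bounds the total divergence
at all scales by $\Ot(1)$. Together these give $\Ot(n)$ significant changes per phase, and
sketches find each in $\Ot(d)$ time.

\subsection{Putting it all together}
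We take $K=\max\{1,\kappa^{1/3},\sqrt{\kappa/n}\}$. Each round costs $n$ evaluations and $nd$
time. Variance reduction on the linear part brings the total number of steps to
$\sqrt n\,\Lambda$, and each step takes time $d$.

\section{Notation and conventions}\label{sec:notation}

\paragraph{General.}
Inequalities and squares of vectors are coordinatewise. We write $f=(f_1,\dots,f_n)$ and
$D_g(a,b)=g(a)-g(b)-\ip{\nabla g(b)}{a-b}$.

\paragraph{Domain.}
Let $\omega:\X\to\R$ be continuous and $1$-strongly convex with respect to a norm
$\|\cdot\|$. Assume $0=\omega(x_0)\le\omega\le R^2/2$, so that $\|x-x_0\|\le R$ on $\X$. In
the \emph{ball setup}, $\omega(x)=\frac12\|x-x_0\|_2^2$. In the \emph{simplex setup},
$\omega$ is the negative entropy shifted by a constant, and $R^2\le2\log d$. Define
\[
\omega^*(\theta)=\max_{x\in\X}\{\ip\theta x-\omega(x)\},\qquad
V_\theta(x)=\omega(x)+\omega^*(\theta)-\ip\theta x,
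\]
and let $Y(\theta)$ be the maximizer. Strong convexity gives
$V_\theta(x)\ge\frac12\|x-Y(\theta)\|^2$, and $V_0=\omega$. Let $|g|\le\|g\|_*$ be the
supremum of $\ip gv$ over $\|v\|\le1$ in the span of $\X-\X$. Then
$\|Y(\theta)-Y(\theta')\|\le|\theta-\theta'|$.

\paragraph{Functions.}
A differentiable function $g$ is $L_f$-Lipschitz if $\|\nabla g(x)\|_*\le L_f$, and
$L_g$-smooth if $\|\nabla g(x)-\nabla g(x')\|_*\le L_g\|x-x'\|$, for all $x,x'\in\X$. We
assume nothing outside $\X$. An \emph{evaluation} returns $f_i(x)$ and $\nabla f_i(x)$ for
one $i$ and one $x\in\X$.

\paragraph{Runtime.}
Arithmetic, $\exp$, $\log$ and drawing a uniform or Gaussian number take unit time. Computing
a norm takes $O(d)$ time. An evaluation takes time $\Tev$, and computing $Y(\theta)$ takes
time $\Tmd$. For a full ball or the full simplex, $\Tmd=O(d)$. The notation $\Ot$ hides
factors polylogarithmic in $n$, $\Lambda$ and the inverse failure probability.

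\section{Dual updates with multi-scale anchors}\label{sec:dual}

In this section we define the dual weights and prove the inequality that governs them. Fix an
integer $M\ge1$ and let
\[
\psi(s)=\begin{cases}s&s\ge0\\-\log(1-s)&s\le0,\end{cases}\qquad
\phi(s)=\begin{cases}M+e^s&s\ge0\\M+1-\log(1-s)&s\le0,\end{cases}\qquad
\Phi(U)=\frac1n\sum_{i\in[n]}\phi(U_i).
\]
The function $\phi$ is convex and increasing. A number or vector is \emph{admissible} if its
entries are at least $1-e^M$. On admissible vectors $\Phi$ is positive.

Fix $T=2^J$ with $J\ge1$. Let $L=J+1$, let $\beta_j=2^{-j}/L$ for $0\le j\le J$, and let
$\beta=\sum_j\beta_j\ge1/L$. For each level $j$, split $[T]$ into consecutive \emph{blocks} of
length $2^j$. Given $U\in\R^n$ and vectors $c_1,c_2,\ldots\in\R^n$, define
\begin{equation}\label{eq:dual}
\xi_t=\frac1\beta\Big(c_t+\sum_{j=0}^J\beta_j\alpha_t^j\Big),\qquad
p_t=\nabla\Phi(\xi_t),\qquad
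\D_t=\sum_{j=0}^J\beta_jD_\Phi(\alpha^j_t,\xi_t).
\end{equation}
Here the \emph{anchor} $\alpha_t^j$ equals $U$ if $t$ is in the first level-$j$ block.
Otherwise it is the average of $\xi_s$ over the preceding level-$j$ block.

\begin{proposition}[Dual progress]\label{prop:dual}
Let $1\le k\le T$. Suppose $U,\xi_1,\dots,\xi_k$ are admissible, and let $r_t\in\R^n$ satisfy
$0\le r_t\le1/(LT)$. Set
\[
\Pi=\Phi(U)+\sum_{t\le k}\big[\ip{p_t}{c_t+r_t}+LT\ip{p_t}{r_t^2}-\D_t\big].
\]
Then $\Phi\big(U+\sum_{t\le k}(c_t+r_t)\big)\le\Pi$ and $\Phi(\xi_k)\le L\,\Pi$.
\end{proposition}

We first collect the properties of $\phi$. For numbers let
$\dist(a,b)=\min\{1,|\psi(a)-\psi(b)|\}$, and for vectors let
$\dist(U,U')^2=\sum_i\dist(U_i,U'_i)^2$. Both are metrics.

\begin{lemma}\label{lem:phi}
The following hold.
\begin{enumerate}
\item[(i)] If $s$ is admissible, then $\phi(s)\ge\max\{\phi'(s),e^s\}$.
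\item[(ii)] If $|x|\le1$, then $\phi'(s+x)\le e\,\phi'(s)$ and
$\phi(s+x)\le\phi(s)+\phi'(s)(x+x^2)$.
\item[(iii)] $(\phi'(a)-\phi'(b))^2\le2\max\{\phi'(a),\phi'(b)\}\,D_\phi(a,b)$.
\item[(iv)] $\dist(a,b)^2\le15D_\phi(a,b)$. Hence $\dist(U,U')^2\le15nD_\Phi(U,U')$.
\item[(v)] If $|\psi(\tilde a)-\psi(a)|\le1$, then $\min\{1,\psi'(\tilde a)|a-b|\}$ and
$\dist(a,b)$ are within a factor $e^2$ of each other.
\end{enumerate}
\end{lemma}
\begin{proof}
We have $\phi'=e^\psi$ and $\psi'=e^{\min\{\psi,0\}}\le1$. Therefore
$(\psi')^2\le\phi''\le\phi'$.

Part (i) follows from the definition. For (ii), $\phi''(s+x)\le\phi'(s+x)\le e^{|x|}\phi'(s)$.
The Taylor remainder is thus at most $\phi'(s)(e^{|x|}-1-|x|)\le\phi'(s)x^2$. For (iii),
substitute $w=\phi'(s)$ in $D_\phi(a,b)=\int_b^a(\phi'(s)-\phi'(b))\,ds$, and use
$\phi''\le\max\{\phi'(a),\phi'(b)\}$ between $a$ and $b$.

For (iv), moving $b$ toward $a$ decreases $D_\phi(a,b)$, so we may assume
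$|\psi(a)-\psi(b)|\le1$. Then $\psi'$ varies by a factor of at most $e$ between $a$ and $b$.
It follows that $D_\phi(a,b)\ge\frac12(a-b)^2\min(\psi')^2\ge\dist(a,b)^2/(2e^2)$.

For (v), on the interval $I=\{s:|\psi(s)-\psi(a)|\le1\}$ the derivative $\psi'$ is within a
factor $e^2$ of $\psi'(\tilde a)$. This proves the claim for $b\in I$. If $b\notin I$, then
$\dist(a,b)=1$, and comparing with the endpoint of $I$ gives
$\psi'(\tilde a)|a-b|\ge e^{-2}$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:dual}]
We follow a probability measure on $\R^n$, keeping track of its mean and of the integral of
$\Phi$. Initially each level owns an atom of mass $1/L$ at $U$. At step $t$ we do three things.

First, each level $j$ moves mass $\beta_j$ from its anchor $\alpha^j_t$ to $\xi_t$.
By~\eqref{eq:dual} the mean increases by $c_t$. The integral changes by
\[
\sum_j\beta_j\big[\ip{p_t}{\xi_t-\alpha_t^j}-D_\Phi(\alpha_t^j,\xi_t)\big]=\ip{p_t}{c_t}-\D_t .
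\]
Second, we shift the piece just moved by level $J$, which has mass $1/(LT)$, by $LTr_t$. The
mean increases by $r_t$. By Lemma~\ref{lem:phi}(ii), the integral increases by at most
$\ip{p_t}{r_t}+LT\ip{p_t}{r_t^2}$.

Third, suppose $t$ ends a block of level $j<J$. That level has then used up its anchor
exactly. We merge its $2^j$ pieces into one atom at their average, which is its next anchor.
This preserves the mean and does not increase the integral.

After $k$ steps the mean is $U+\sum_t(c_t+r_t)$ and the integral is at most $\Pi$. Jensen's
inequality gives the first claim. The second holds because level $0$ has mass $1/L$ at $\xi_k$
and all atoms are admissible.
\end{proof}

\section{Weight maintenance data structure}\label{sec:ds}

We now show that the weights $p_t$ can be tracked at a cost controlled by the terms $\D_t$,
which Proposition~\ref{prop:dual} subtracts.

\begin{theorem}[Weight maintenance]\label{thm:ds}
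In~\eqref{eq:dual}, suppose $c_t=\HH w_t$, where $\HH\in\R^{n\times(d+1)}$ is given and at
most $T$ vectors $w_t$ arrive one at a time. There are vectors $\tilde p_t$, determined by
$U,\HH,w_1,\dots,w_t$, such that $p_t/e\le\tilde p_t\le e\,p_t$.

Moreover, there is a randomized data structure with the following guarantee. If the $w_t$ are
independent of its sketches, then with probability $1-\delta$ its total update time is
\[
\Ot\Big(d\Big(n+T+n\sum_t\D_t\Big)\Big),
\]
and at every step it supports these operations. In time $\Ot(d)$ it returns
$\|\tilde p_t\|_1$, an entry of $\tilde p_t$ or $p_t$, or an index drawn proportionally to
$\tilde p_t$. In time $O(nd)$ it returns any anchor. Here $\Ot$ also hides powers of $\log T$.
\end{theorem}

The building block is a standard search through a tree of norm sketches.

\begin{lemma}[Heavy rows]\label{lem:heavy}
Given $\HH$ and $\mu\in\R^n$, there is a data structure that is built in time $\Ot(nd)$ and
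changes one entry of $\mu$ in time $\Ot(d)$. For a query $(w,\vartheta)$, let
$x_i=\mu_i(\HH w)_i$. If $\mu$ and the query are independent of the sketches, then with
probability $1-\delta$ it returns exactly $\{i:|x_i|\ge\vartheta\}$ in time
$\Ot\big(d\big(1+\sum_i\min\{1,x_i^2/\vartheta^2\}\big)\big)$.
\end{lemma}
\begin{proof}
Draw independent $s_i\sim\mathcal N(0,I_k/k)$ with $k=O(\log(2n/\delta))$. Take a balanced
binary tree whose nodes are intervals $I\subseteq[n]$. At node $I$ store the $k\times(d+1)$
matrix $\sum_{i\in I}\mu_is_i\HH_{i:}$. Changing $\mu_i$ affects $O(\log 2n)$ nodes.

The product of the stored matrix with $w$ has squared norm distributed as
$\|x_I\|_2^2\,\chi^2_k/k$. With probability $1-\delta$, this estimate is within a factor $2$
of $\|x_I\|_2^2$ at every node. Starting at the root, expand each visited node whose estimate
is at least $\vartheta^2/2$. At each leaf reached, compute $x_i$ exactly.

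Every leaf with $|x_i|\ge\vartheta$ is reached. Every expanded node has
$\sum_{i\in I}\min\{1,x_i^2/\vartheta^2\}\ge1/4$, and nodes of equal depth are disjoint. This
gives the time bound.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ds}]
By induction, every $\xi_t$ and every anchor has the form $U+\HH w$. We store the coefficient
vectors $w$ and their running block sums, at cost $O(dL)$ per step. Any single entry can then
be computed in time $O(d)$.

\paragraph{The approximation.}
Write $\alpha_t^{-1}=\xi_t$, and regard every step as a block of level $-1$. Let
$\tilde\alpha_t^J=\alpha^J_t=U$. For $j=J-1,\dots,-1$, obtain $\tilde\alpha_t^j$ from
$\tilde\alpha_t^{j+1}$ by overwriting entry $i$ with its exact value $\alpha^j_{t,i}$ whenever
\begin{equation}\label{eq:flag}
\psi'(\tilde\alpha^{j+1}_{t,i})\,\big|\alpha^j_{t,i}-\alpha^{j+1}_{t,i}\big|\ge\frac1{8L}.
\end{equation}
We claim that $|\psi(\tilde\alpha^j_{t,i})-\psi(\alpha^j_{t,i})|\le(J-j)/L$. Assume this at
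level $j+1$. An overwritten entry has no error. For any other entry, Lemma~\ref{lem:phi}(v)
gives $|\psi(\alpha^j_{t,i})-\psi(\alpha^{j+1}_{t,i})|\le e^2/(8L)<1/L$, which proves the
claim. Since $\phi'=e^\psi$, the vector $\tilde p_t=\nabla\Phi(\tilde\alpha_t^{-1})$ is within
a factor $e$ of $p_t$.

\paragraph{Implementation.}
The vector $\tilde\alpha^j_t$ is constant on each level-$j$ block. We store one vector
$\tilde\alpha$, a stack of the overwrites made to it, and a tree of partial sums of
$\nabla\Phi(\tilde\alpha)$ for sampling. We also keep the structure of Lemma~\ref{lem:heavy}
with $\mu_i=\psi'(\tilde\alpha_i)$.

At each step, let $j<J$ be the highest level at which a new block starts. We undo the
overwrites of levels $-1,\dots,j$ and then recompute levels $j,\dots,-1$ in this order. Each
level needs one query to find the entries satisfying~\eqref{eq:flag}. By
Lemma~\ref{lem:phi}(v), the query for a level-$j'$ block, its overwrites and their later
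undoing take time $\Ot(d(1+\dist(\alpha^{j'}_t,\alpha^{j'+1}_t)^2))$.

There are $O(T)$ queries. When all are answered exactly, the sequence of operations does not
depend on the sketches. A union bound over this sequence shows that, with probability
$1-\delta$, all answers are exact and meet their time bounds.

\paragraph{Total cost.}
Consider a completed block of level $0\le j<J$. Apply the triangle inequality through $\xi_t$,
use Lemma~\ref{lem:phi}(iv), and average over the block:
\[
\dist(\alpha^j,\alpha^{j+1})^2\le30n\,2^{-j}\sum_{t\in\text{block}}
\big[D_\Phi(\alpha_t^j,\xi_t)+D_\Phi(\alpha_t^{j+1},\xi_t)\big].
\]
These bounds sum to at most $90nL\sum_t\D_t$. Level $-1$ contributes at most $15nL\sum_t\D_t$.
Each level has at most one unfinished block, which contributes at most $n$.
\end{proof}

\section{Variance-reduced ball acceleration}\label{sec:accel}

This section solves a normalized feasibility problem. Let $\Lambda\ge1$ and
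$0\le\kappa\le\Lambda^2$. Set
\[
M=\lceil C\log(2n\Lambda)\rceil,\qquad K=\max\{1,\kappa^{1/3},\sqrt{\kappa/n}\}\le\Lambda,
\]
where $C$ is a large absolute constant. We choose $C$ so that $M\ge1000$ and $2^M$ exceeds the
finitely many polynomials in $n,\Lambda,M$ that occur below.

\begin{theorem}\label{thm:feas}
Let $R=1$. Suppose each $f_i$ is convex, $M\Lambda$-Lipschitz and $M\kappa$-smooth, with
$|f_i|\le3M\Lambda$ on $\X$. Suppose also that $f(u)\le0$ for some $u\in\X$. Then with
probability at least $0.7$, Algorithm~1 returns $x$ with $\fmax(x)\le M$, using $\Ot(nK)$
evaluations and additional time
\[
\Ot\big(ndK+(d+\Tmd)\,\Lambda\min\{\sqrt n,\Lambda\}\big).
\]
\end{theorem}

\subsection{The algorithm}
Define
\[
\tau=\frac1{M^3K},\quad\rho=\sqrt\tau,\quad G=\tau M\Lambda,\quad\ell=\tau^2M\kappa,\quad
P=20M^2,\quad N=\lceil400M/\tau\rceil .
\]
Let $b=2^{j^\star}$ be the least power of two that is at least $\min\{n,\Lambda^2/K^2\}$. Let
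$T=2^J$ be the least power of two that is at least $2\sqrt b\,\Lambda/K$. Then $b\le2n$,
$b\le T$ and $L=J+1\le M$. Since $\kappa/K^2\le b$ and $\kappa\le K^3$,
\begin{equation}\label{eq:params}
\frac GT\le\frac1{2M^2\sqrt b},\qquad\ell\le\frac b{M^5},\qquad\ell\rho^2\le\frac1{M^8}.
\end{equation}

\medskip\hrule\smallskip
\noindent\textbf{Algorithm 1.} Set $x=x_0$, $A=1/(3M\Lambda)$, $\theta=0$ and $U=0$. While
$A<1$, and at most $N$ times, run the following \emph{round}. Then return $x$.
\begin{enumerate}
\item Let $h(v)=f((1-\tau)x+\tau v)-(1-\tau)f(x)$ and $y=Y(\theta)$. Set $\bar z=y$,
$B=2^{-M}A$ and $\Gamma=0$.
\item Run $M$ \emph{phases}. A phase evaluates all $h_i$ at $\bar z$, stores the linearization
$\bar h$ of $h$ at $\bar z$, and starts~\eqref{eq:dual} afresh from the current $U$. It then
performs the following \emph{steps} for $t=1,\dots,T$.
\begin{enumerate}
\item Let $\bar p_t=\nabla\Phi(\alpha_t^{j^\star})$ and
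$\bar g_t=\sum_i\bar p_{t,i}\nabla h_i(\bar z)$. These change only once every $b$ steps.
\item Write $v(s)=Y(\theta-\Gamma-s\bar g_t)$. If $\|v(B/T)-y\|\le\rho$, set $\gamma_t=B/T$.
Otherwise the step is \emph{short}. In that case set $\gamma_t=0$ if
$\|v(0)-y\|\ge\rho/2$, and otherwise find by bisection $\gamma_t\in(0,B/T)$ with
$\rho/2\le\|v(\gamma_t)-y\|\le\rho$.
\item Set $v_t=v(\gamma_t)$, $z_t=(\bar z+v_t)/2$ and $c_t=\gamma_t\bar h(v_t)$. This defines
$p_t$ through~\eqref{eq:dual} and $\tilde p_t$ through Theorem~\ref{thm:ds}.
\item Draw $i$ from the distribution $q\propto\tilde p_t+\bar p_t$ and, independently,
$\chi\sim\mathrm{Bernoulli}(b/T)$. With $\Delta_{t,i}=\nabla h_i(z_t)-\nabla h_i(\bar z)$, set
\[
g_t=\bar g_t+\frac{p_{t,i}-\bar p_{t,i}}{q_i}\nabla h_i(\bar z)
+\chi\,\frac Tb\,\frac{p_{t,i}}{q_i}\,\Delta_{t,i},\qquad\Gamma\gets\Gamma+\gamma_tg_t .
\]
An evaluation is needed only if $\chi=1$.
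\end{enumerate}
A phase ends after $T$ steps or after a short step. At its end, let $B^+=B+\sum_t\gamma_t$ and
$\bar z^+=(B\bar z+\sum_t\gamma_tv_t)/B^+$. Update
\[
U\gets U+B^+h(\bar z^+)-Bh(\bar z),\qquad(B,\bar z)\gets(B^+,\bar z^+).
\]
After a short step, skip the remaining phases.
\item Set $x\gets(Ax+\tau B\bar z)/(A+\tau B)$, then $A\gets A+\tau B$ and
$\theta\gets\theta-\Gamma/2$.
\end{enumerate}
\hrule\medskip

Until the last paragraph of this section, we analyze the run in which the data structure
returns the vectors $\tilde p_t$ without error. The following facts hold in every round.
\begin{itemize}
\item Each $h_i$ is convex, $G$-Lipschitz and $\ell$-smooth. Also $|h_i|\le5G$,
$|\bar h_i|\le7G$ and $h(u)\le\tau f(u)\le0$.
\item $B\le A<1$, so $\gamma_t\le1/T$. A round with no short step ends with $B=A$.
\item $\|\bar z-y\|\le\rho$. If $\gamma_t>0$, then $\|v_t-y\|\le\rho$ and so
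$\|z_t-\bar z\|\le\rho$.
\item By~\eqref{eq:params}, $\|c_t/\beta\|_\infty\le7GL/T\le1$. A phase changes $U$ by at most
$10G$ in each entry. Hence $U$ and $\xi_t$ are bounded by $10GMN+T$, and are admissible.
\end{itemize}

\subsection{The primal steps}
Let $\reg_t=\gamma_t\ip{g_t}{v_t-u}-\gamma_t^2|g_t-\bar g_t|^2$. The next lemma shows that
reaching the boundary of the ball is itself progress. This is the purpose of the factor $1/2$
in the update of $\theta$.

\begin{lemma}\label{lem:primal}
Number the steps of a round consecutively, and let $\Gamma_k$ be the value of $\Gamma$ after
step $k$. Then
\[
\sum_{t\le k}\reg_t\le2V_\theta(u)-2V_{\theta-\Gamma_k/2}(u)-\tfrac16\|v_k-y\|^2 .
\]
\end{lemma}
\begin{proof}
Let $\Psi(\Gamma)=\omega^*(\theta)-\omega^*(\theta-\Gamma)$. For all $v\in\X$,
\begin{equation}\label{eq:identity}
\ip\Gamma v+V_\theta(v)=\Psi(\Gamma)+V_{\theta-\Gamma}(v).
\end{equation}
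So the left side has minimum $\Psi(\Gamma)$, attained at $Y(\theta-\Gamma)$. In particular,
$\Psi(\Gamma_{t-1}+\gamma_t\bar g_t)\ge\Psi(\Gamma_{t-1})+\gamma_t\ip{\bar g_t}{v_t}$.
Applying~\eqref{eq:identity} to $\Gamma_{t-1}+\gamma_t\bar g_t$ gives
\begin{align*}
\ip{\Gamma_t}v+V_\theta(v)
&\ge\Psi(\Gamma_{t-1})+\gamma_t\ip{g_t}{v_t}+\tfrac12\|v-v_t\|^2+\gamma_t\ip{g_t-\bar g_t}{v-v_t}\\
&\ge\Psi(\Gamma_{t-1})+\gamma_t\ip{g_t}{v_t}-\gamma_t^2|g_t-\bar g_t|^2+\tfrac14\|v-v_t\|^2 .
\end{align*}
Use this with $v=Y(\theta-\Gamma_t)$ for $t<k$, and with $v=y^+:=Y(\theta-\Gamma_k/2)$ for
$t=k$. Summing, and using $\Psi(0)=0$,
\[
\sum_{t\le k}\reg_t\le\ip{\Gamma_k}{y^+-u}+V_\theta(y^+)-\tfrac14\|y^+-v_k\|^2 .
\]
Identity~\eqref{eq:identity} for $\Gamma_k/2$, at $u$ and at $y^+$, gives
\[
\ip{\Gamma_k}{y^+-u}=2V_\theta(u)-2V_{\theta-\Gamma_k/2}(u)-2V_\theta(y^+).
\]
Finally, $V_\theta(y^+)+\frac14\|y^+-v_k\|^2\ge\frac12\|y^+-y\|^2+\frac14\|y^+-v_k\|^2
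\ge\frac16\|v_k-y\|^2$.
\end{proof}

\subsection{Linearization error and variance}
The usual bound $|\nabla g(a)-\nabla g(a')|^2\le2\ell D_g(a,a')$ can fail when $g$ is defined
only on $\X$~\cite{Dro20}. The following substitute loses a logarithmic factor. Its first step
is a form of the Baillon--Haddad theorem; see~\cite{PV21}.

\begin{lemma}\label{lem:coco}
If $g$ is convex and $\ell$-smooth on $\X$, then for all $a,a'\in\X$,
\[
|\nabla g(a)-\nabla g(a')|^2\le2M\ell\,D_g(a,a')+2\cdot4^{-M}\ell^2\|a-a'\|^2 .
\]
\end{lemma}
\begin{proof}
We may assume $\ell>0$. We first show that
\begin{equation}\label{eq:BH}
|\nabla g(a)-\nabla g(a')|^2\le\ell\,\ip{\nabla g(a)-\nabla g(a')}{a-a'}.
\end{equation}
Suppose $\X$ contains the balls of radius $\|a-a'\|$ around $a$ and $a'$, taken within its
affine hull. For $a+w$ in the first ball, bound $g(a+w)$ below by convexity at $a'$ and above
by smoothness at $a$. This gives
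$D_g(a,a')\ge\ip{\nabla g(a')-\nabla g(a)}w-\frac\ell2\|w\|^2$. The best $w$ has norm
$|\nabla g(a)-\nabla g(a')|/\ell\le\|a-a'\|$, so
$D_g(a,a')\ge|\nabla g(a)-\nabla g(a')|^2/(2\ell)$. Adding the symmetric inequality
gives~\eqref{eq:BH}. For any $a,a'$ in the relative interior, cut the segment into short equal
pieces, apply this to each piece, and use Cauchy--Schwarz. Continuity extends~\eqref{eq:BH} to
all of $\X$.

Now let $a_j=a+2^{-j}(a'-a)$, so that $a-a_{j+1}=a_{j+1}-a_j$. The three-point identity
and~\eqref{eq:BH} give
\[
D_g(a,a_j)-D_g(a,a_{j+1})\ge\ip{\nabla g(a_{j+1})-\nabla g(a_j)}{a_{j+1}-a_j}
\ge|\nabla g(a_{j+1})-\nabla g(a_j)|^2/\ell .
\]
Summing over $j<M$ and using Cauchy--Schwarz,
$|\nabla g(a')-\nabla g(a_M)|^2\le M\ell D_g(a,a')$. Since
$|\nabla g(a_M)-\nabla g(a)|\le2^{-M}\ell\|a-a'\|$, the lemma follows.
\end{proof}

For the analysis only, define
\[
\sigma_{t,i}=D_{h_i}(\bar z,z_t)+4^{-M},\qquad
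r_t=2\gamma_t\big(h(z_t)-\bar h(z_t)\big),\qquad
\nabla_t=\sum_ip_{t,i}\nabla h_i(z_t).
\]
When $\gamma_t>0$, Lemma~\ref{lem:coco} and~\eqref{eq:params} give
\begin{equation}\label{eq:Delta}
|\Delta_{t,i}|^2\le2M\ell\,\sigma_{t,i}.
\end{equation}

\begin{lemma}[Linearization error]\label{lem:residual}
A phase increases $U$ by at most $\sum_t(c_t+r_t)$. In every step, $0\le r_t\le1/(LT)$ and
\[
\ip{p_t}{c_t+r_t}+LT\ip{p_t}{r_t^2}\le
\gamma_t\ip{\nabla_t}{v_t-u}-\tfrac12\gamma_t\ip{p_t}{\sigma_t}+4^{-M}\gamma_t\|p_t\|_1 .
\]
\end{lemma}
\begin{proof}
Since $\bar h$ is affine, $c_t+r_t=\gamma_t(2h(z_t)-h(\bar z))$. We also have
$B^+\bar z^+=(B-\sum_t\gamma_t)\bar z+\sum_t2\gamma_tz_t$ and $\sum_t\gamma_t\le B$. Convexity
of $h$ now gives the first claim.

The remaining claims are trivial if $\gamma_t=0$, so let $\gamma_t>0$. By convexity,
\[
0\le r_{t,i}\le2\gamma_t\ip{\Delta_{t,i}}{z_t-\bar z}\le2\gamma_t\rho|\Delta_{t,i}|
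\le2\ell\rho^2/T\le1/(LT).
\]
Together with~\eqref{eq:Delta}, this gives
$LTr_{t,i}^2\le8LM\ell\rho^2\gamma_t\sigma_{t,i}\le\frac12\gamma_t\sigma_{t,i}$. Next, since
$z_t-\bar z=v_t-z_t$,
\begin{align*}
2h_i(z_t)-h_i(\bar z)&=h_i(z_t)+\ip{\nabla h_i(z_t)}{v_t-z_t}-D_{h_i}(\bar z,z_t)\\
&\le h_i(u)+\ip{\nabla h_i(z_t)}{v_t-u}-\sigma_{t,i}+4^{-M}.
\end{align*}
Multiply by $\gamma_tp_{t,i}$, sum over $i$, and use $h(u)\le0$.
\end{proof}

Call step $t$ \emph{good} if $\Phi(\alpha^j_t)\le P$ for all $j$. Let $\E_t$ denote expectation
over the pair $(i,\chi)$ drawn in that step.

\begin{lemma}[Variance]\label{lem:variance}
In a good step, $\|\bar p_t\|_1\le P$, $\|p_t\|_1\le eP$, $\E_tg_t=\nabla_t$ and
\[
\gamma_t^2\,\E_t|g_t-\bar g_t|^2\le\tfrac12\D_t+\tfrac12\gamma_t\ip{p_t}{\sigma_t}.
\]
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:phi}(i), $\|\nabla\Phi\|_1\le\Phi\le P$ on the convex hull of the anchors.
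The point $\xi_t$ is within $1$ of this hull in the $\infty$-norm, so Lemma~\ref{lem:phi}(ii)
gives $\|p_t\|_1\le eP$. Unbiasedness is immediate from the definition of $g_t$.

We have $\|\tilde p_t+\bar p_t\|_1\le(e^2+1)P$, and hence
$q_i\ge\max\{p_{t,i},\bar p_{t,i}\}/(23P)$. We may assume $\gamma_t>0$. Then
Lemma~\ref{lem:phi}(iii) and~\eqref{eq:Delta} give
\begin{align*}
\E_t|g_t-\bar g_t|^2
&\le46P\Big[G^2\sum_i\frac{(p_{t,i}-\bar p_{t,i})^2}{\max\{p_{t,i},\bar p_{t,i}\}}
+\frac Tb\sum_ip_{t,i}|\Delta_{t,i}|^2\Big]\\
&\le92P\Big[G^2D_\Phi(\alpha_t^{j^\star},\xi_t)+\frac{TM\ell}b\ip{p_t}{\sigma_t}\Big].
\end{align*}
By~\eqref{eq:params} and $\gamma_t\le1/T$,
\[
92PG^2\gamma_t^2\le\frac{460}{M^2b}\le\frac{\beta_{j^\star}}2
\qquad\text{and}\qquad
\frac{92PTM\ell\gamma_t}b\le\frac{1840}{M^2}\le\frac12 .\qedhere
\]
\end{proof}

\subsection{Proof of Theorem~\ref{thm:feas}}

\paragraph{A supermartingale.}
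Number all steps of the run consecutively, and let $S_t$ count the short steps up to $t$.
Define
\begin{align*}
\Pi_t&=\Phi(0)+\sum_{s\le t}\big[\ip{p_s}{c_s+r_s}+LT\ip{p_s}{r_s^2}-\D_s\big],\\
X_t&=\gamma_t\ip{\nabla_t-g_t}{v_t-u}+\gamma_t^2|g_t-\bar g_t|^2
-\tfrac12\D_t-\tfrac12\gamma_t\ip{p_t}{\sigma_t},
\end{align*}
and $Z_t=M+3+\sum_{s\le t}X_s$. Apply Proposition~\ref{prop:dual} phase by phase, using
Lemma~\ref{lem:residual} and the monotonicity of $\Phi$. This gives
\begin{equation}\label{eq:Pi}
0\le\Phi(\xi_t)\le L\,\Pi_t,\qquad\text{and}\qquad
\Phi(U)\le\Pi_t\ \text{ after a phase that ends at step }t.
\end{equation}
By Lemma~\ref{lem:residual},
\[
\Pi_t-\Pi_{t-1}\le X_t+\reg_t-\tfrac12\D_t+4^{-M}\gamma_t\|p_t\|_1 .
\]
A short step has $\|v_t-y\|\ge\rho/2$ and ends its round. Telescoping Lemma~\ref{lem:primal}
over rounds therefore gives $\sum_{s\le t}\reg_s\le2V_0(u)-\tau S_t/24\le1-\tau S_t/24$.

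Suppose steps $1,\dots,t$ are good. The $\gamma_s$ of one round sum to at most $1$, so the
terms $4^{-M}\gamma_s\|p_s\|_1$ sum to at most $4^{-M}NeP\le1$. As $\Phi(0)=M+1$, we obtain
\begin{equation}\label{eq:master}
\Pi_t+\frac12\sum_{s\le t}\D_s+\frac\tau{24}S_t\le Z_t .
\end{equation}

Let $t^\star$ be the first step with $Z_t>10(M+3)$, or the last step if there is none. Every
step $t\le t^\star$ is good, by induction. Indeed, \eqref{eq:Pi} and~\eqref{eq:master} bound
$\Phi$ by $10L(M+3)\le P$ at the current $U$ and at all earlier $\xi_s$. Each anchor is $U$ or
an average of such $\xi_s$.

Lemma~\ref{lem:variance} now gives $\E_tX_t\le0$ for $t\le t^\star$. So $Z$ stopped at
$t^\star$ is a supermartingale, and it is nonnegative by~\eqref{eq:master}. By Markov's
inequality, with probability at least $0.9$ we have $Z_t\le10(M+3)$ throughout the run. Assume
this event from now on.

\paragraph{Correctness.}
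By~\eqref{eq:master} there are at most $240(M+3)/\tau$ short steps. A round without one
multiplies $A$ by $1+\tau$, so there are at most $\lceil M/\tau\rceil$ such rounds. The
algorithm therefore reaches $A\ge1$ in fewer than $N$ rounds.

Consider a round that ends with values $B,\bar z$ and produces $A^+,x^+$. We have
\[
A^+x^+=(A-(1-\tau)B)\,x+B\big((1-\tau)x+\tau\bar z\big),
\]
so convexity gives $A^+f(x^+)\le Af(x)+Bh(\bar z)$. In the same round $U$ increases by exactly
$Bh(\bar z)-2^{-M}Ah(y)$. Initially $Af(x)-U\le1$. Thus at the end
\[
Af(x)\le U+1+5GN2^{-M}\le U+2 .
\]
Lemma~\ref{lem:phi}(i) gives $e^{U_i}\le n\Phi(U)\le10n(M+3)$. Since $A\ge1$, we conclude that
$\fmax(x)\le2+\log(10n(M+3))\le M$.

\paragraph{Complexity.}
There are at most $MN=\Ot(K)$ phases. Each uses $O(n)$ evaluations outside its steps, and in
expectation at most $b\le2n$ inside them. With probability $0.9$, the total is $\Ot(nK)$.

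The number of steps is $\Ot(KT)=\Ot(\sqrt b\,\Lambda)=\Ot(\Lambda\min\{\sqrt n,\Lambda\})$.
The map $s\mapsto v(s)$ is $PG$-Lipschitz, so a bisection computes $Y$ only $\Ot(1)$ times.
Computing $\bar p_t$ and $\bar g_t$, and preparing to sample from $\bar p_t$, costs $O(ndT/b)$
per phase. This is $O(dT)$ if $b\ge n$. Otherwise $b\ge\Lambda^2/K^2$, so $T\le4b$ and the
cost is $O(nd)$.

In each phase we apply Theorem~\ref{thm:ds} with fresh sketches, writing
$\bar h(v)=\HH(v,1)$. By~\eqref{eq:master}, $\sum_t\D_t\le20(M+3)$. The data structures
therefore take total time $\Ot(Kd(n+T))$. The error-free run that we analyzed is independent
of the sketches. Taking $\delta=1/(10MN)$, with probability $0.9$ the actual run coincides
with it and meets these time bounds. A union bound over the three events completes the proof.
\qed

\section{Runtime bounds}\label{sec:runtime}

We now remove the normalization and then specialize the result.

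\subsection{General convex functions}

\begin{theorem}\label{thm:main}
Let $\X$, $\omega$ and $R$ be as in Section~\ref{sec:notation}, for an arbitrary norm. Let
$f_1,\dots,f_n$ be convex, $L_f$-Lipschitz and $L_g$-smooth on $\X$. For $\eps>0$, let
$\kappa=L_gR^2/\eps$ and $\Lambda=\max\{1,L_fR/\eps,\sqrt\kappa\}$. There is an algorithm that,
with probability at least $1-\delta$, returns $x\in\X$ with
$\fmax(x)\le\min_\X\fmax+\eps$. It always makes
\[
\Ot\big(n+n\kappa^{1/3}+\sqrt{n\kappa}\big)
\]
evaluations, and it runs in time
\begin{equation}\label{eq:runtime}
\Ot\Big((\Tev+d)\big(n+n\kappa^{1/3}+\sqrt{n\kappa}\big)
+(\Tmd+d)\,\Lambda\min\{\sqrt n,\Lambda\}\Big).
\end{equation}
\end{theorem}

Taking $\delta=1/\Lambda$ gives expected error $O(\eps)$. For $1\le\kappa\le\Lambda^2$, the
bound in~\cite[Theorem~8.1]{CJJS24} is
\[
\Ot\Big(n(\Tev+d)\kappa^{1/3}+n\big((\Tev+d)\Lambda\big)^{2/3}+(\Tev+\Tmd+d)\Lambda^2\Big).
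\]
Since $\sqrt{n\kappa}\le n+\Lambda^2$, the bound~\eqref{eq:runtime} is at most the sum of the
first and third terms alone.

\begin{proof}
Increase $L_f$ if necessary, so that $L_fR=\Lambda\eps$. Let $F_0=\fmax(x_0)$. The optimal
value $f^\star$ lies in $[F_0-L_fR,F_0]$. If $f_i(x_0)<F_0-2L_fR$, add a constant to $f_i$ to
make the two sides equal. This does not change $\fmax$. Afterwards, $|f_i-\lambda|\le3L_fR$ on
$\X$ for every $\lambda\in[F_0-L_fR,F_0]$.

Divide the norm by $R$ and $\omega$ by $R^2$. For $\lambda$ in this interval with
$\lambda\ge f^\star$, the functions $M(f_i-\lambda)/\eps$ satisfy the assumptions of
Theorem~\ref{thm:feas}. So with probability $0.7$, Algorithm~1 finds $x$ with
$\fmax(x)\le\lambda+\eps$ within the stated budgets. For any $\lambda$, we stop a run that
exceeds these budgets, and we check its output with $n$ evaluations.

Now bisect on $\lambda$, making $O(\log(2\Lambda/\delta))$ runs for each value. If some run
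passes the check, keep its point and lower the upper endpoint to $\lambda$. Otherwise raise the
lower endpoint to $\lambda$. With probability $1-\delta$, the lower endpoint never exceeds
$f^\star$. After $O(\log2\Lambda)$ values the interval has length at most $\eps$. The best point
found, including $x_0$, is then $2\eps$-optimal. Running with $\eps/2$ proves the theorem.
\end{proof}

\subsection{Matrix games}

\begin{corollary}\label{cor:games}
Let $\X$ be the unit Euclidean ball with $\|a_i\|_2\le1$, or the simplex with
$\|a_i\|_\infty\le1$. With probability $1-\delta$, an $\eps$-optimal minimizer of
$\max_{i\in[n]}a_i^\top x$ can be found in time $\Ot(nd+d\sqrt n/\eps)$, where $\Ot$ also hides
powers of $\log d$.
\end{corollary}
\begin{proof}
Apply Theorem~\ref{thm:main} with $\kappa=0$, $\Lambda=\Ot(1/\eps)$ and $\Tev,\Tmd=O(d)$.
\end{proof}

\subsection{Minimum enclosing ball}

\begin{corollary}
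Given $a_1,\dots,a_n\in\R^d$ and $\eps\in(0,1)$, with probability $1-\delta$ we can find an
enclosing ball of radius at most $1+\eps$ times the optimum in time $\Ot(nd+d\sqrt{n/\eps})$.
\end{corollary}
\begin{proof}
Normalize so that $a_1=0$ and $\max_i\|a_i\|_2=1$. The optimal radius is then at least $1/2$,
and the optimal center satisfies $\|x_\star\|_2\le1$. Let $f_i(x)=\frac12\|x-a_i\|_2^2$. We use
restarts, as in~\cite{CJJS24}.

Set $x^{(0)}=0$. Given $\|x^{(k)}-x_\star\|_2\le2^{-k}$, apply Theorem~\ref{thm:main} on the
ball of radius $2^{-k}$ around $x^{(k)}$, with accuracy $4^{-k}/8$. Strong convexity gives
$\|x^{(k+1)}-x_\star\|_2\le2^{-k-1}$. In this call $\kappa=8$ and $\Lambda=O(2^k)$, so it takes
time $\Ot(nd+d\sqrt n\,2^k)$. Stop after the first call with accuracy at most $\eps/4$. Its
output is the center of a ball with the required radius.
\end{proof}

\section{A lower bound in the simplex setup}\label{sec:lower}

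In the ball setup, for $1\le\kappa\le\Lambda^2$ and sufficiently large $d$, every randomized
algorithm needs $\Omega(n\kappa^{1/3}+\sqrt{n\kappa})$ evaluations~\cite{CJJS21}. We carry this
bound over to the $\ell_1$ norm. Our first construction adapts the chain of~\cite{CJJS21}. The
second is a direct sum of smoothed maxima in the style of~\cite{GN15}. The hard domain is a
convex subset of the simplex, as the setup allows. By scaling we may take $\eps=1$.

\begin{theorem}\label{thm:lower}
Let $\kappa\ge C_0\log^2(2n\kappa)$ for a large absolute constant $C_0$. There are a simplex
setup with $R=O(1)$ and dimension $\mathrm{poly}(n,\kappa)$, and a distribution over convex,
$\kappa$-smooth, $\sqrt\kappa$-Lipschitz functions $f_1,\dots,f_n$, with the following
property. Any randomized algorithm that finds a $1$-optimal point with probability $1/2$ needs
$\widetilde\Omega(n\kappa^{1/3}+\sqrt{n\kappa})$ evaluations.
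\end{theorem}

\begin{proof}
Let $H=C_1\log(2n\kappa)$ for a large constant $C_1$, and let $c>0$ be a small constant.

\paragraph{A local smooth maximum.}
For $a\in\R^k$ with $k\le e^H$, let
\[
\sm(a)=\max_{p\in\Delta^k}\big\{\ip pa-\tfrac12\|p\|_q^2\big\},\qquad q=1+1/H,
\]
where $\Delta^k$ is the simplex. Then $\max a-\frac12\le\sm(a)\le\max a$. The function
$\frac12\|p\|_q^2$ is $(q-1)$-strongly convex in $\ell_q$, and $\|p\|_1\le e\|p\|_q$. Hence
$\sm$ is convex, $1$-Lipschitz and $e^2H$-smooth in $\ell_\infty$. The partial derivatives of
$\frac12\|p\|_q^2$ on $\Delta^k$ lie in $[0,1]$. So an entry smaller than $\max a-1$ receives
zero weight, and deleting it changes neither the value nor the gradient.

\paragraph{Hidden linear forms.}
For integers $m,F\ge1$, let $d=49m^2H^2F$, rounded up, and let
\[
\X=\big\{x=\tfrac1{2d}(\mathbf1+w,\mathbf1-w):w\in[-1,1]^d\big\}\subset\Delta^{2d}.
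\]
The entropy varies by at most $\log2$ on $\X$. Draw independent uniform
$u_1,\dots,u_F\in\{\pm1\}^d$ and set
\[
Z_k(x)=7m\sqrt{HF}\,\ip{(u_k,-u_k)}x=7m\sqrt{HF}\,\ip{u_k}w/d .
\]
Each $Z_k$ is $7m\sqrt{HF}$-Lipschitz in $\ell_1$. By Hoeffding's inequality, each of the
following fails with probability at most $2e^{-H/2}$:
\begin{itemize}
\item $|Z_k(x)|\le1$, for a given $k$ and a point $x\in\X$ independent of $u_k$;
\item a given entry of $w^\star=(HF)^{-1/2}\sum_ku_k$ lies in $[-1,1]$;
\item $|Z_k(x^\star)-7m|\le1$ for a given $k$, where $x^\star$ corresponds to $w^\star$.
\end{itemize}
We use only $\mathrm{poly}(n,\kappa,H)$ of these events, so all hold with probability at least
$0.9$. In each construction we run the algorithm against a truncated oracle and show that, on
these events, its answers equal the true ones.

\paragraph{The term $n\kappa^{1/3}$.}
Take $F=m=\lfloor c(\kappa/H^2)^{1/3}\rfloor\ge1$ and $Z_0=7m$. Call $Z_{k-1}-Z_k-4$
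\emph{link} $k$. Assign it to an independent uniform index $\pi_k\in[n]$. Let $f_i$ be $\sm$
applied to $0$ and the links assigned to $i$. These functions are $O(H^2m^3)$-smooth and
$O(\sqrt{Hm^3})$-Lipschitz, as required. We have $\fmax(x^\star)\le0$. If $|Z_m(x)|\le1$, then
some link is at least $2$, and $\fmax(x)\ge3/2$.

The truncated oracle keeps a counter $j$, initially $1$. On a query to $f_i$ it increments $j$
if $j\le m$ and $i=\pi_j$. It then answers using only the links with index below the counter. A
query made at counter $j$ is independent of $u_j,\dots,u_m$. Links beyond $j$ are therefore at
most $-2$ there and can be deleted. Link $j$ is included whenever it belongs to $f_i$. So the
answers are correct. If the counter ends at most $m$, the output has $|Z_m|\le1$ and is not
$1$-optimal.

When the counter reaches $j$, the index $\pi_j$ is still uniform. The counter thus advances in
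fewer than $n/20$ queries with probability at most $1/20$. Passing all $m$ values within
$nm/40$ queries requires at least $m/2$ such quick advances. By Markov's inequality this has
probability at most $0.1$. So $nm/40$ queries succeed with probability at most $0.2$.

\paragraph{The term $\sqrt{n\kappa}$.}
Take $m=\lfloor c\sqrt{\kappa/(nH^2)}\rfloor$. If $m=0$, then $\sqrt{n\kappa}=O(nH)$ and the
first construction suffices. Otherwise let $F=nm$, index the forms by $[n]\times[m]$, and set
\[
f_i=\tfrac1m\sm\big((-Z_{i,k}-4k)_{k\in[m]}\big).
\]
These functions are $O(H^2nm^2)$-smooth and $O(\sqrt{Hnm})$-Lipschitz, and
$\fmax(x^\star)\le-7$.

The truncated oracle answers the $j$th query to $f_i$ using only the entries $k\le j$. That
query is independent of $u_{i,k}$ for $k\ge j$. Each entry $k>j$ is then at least $2$ below
entry $j$, so the answer is correct. After fewer than $nm$ queries, some $u_{i,m}$ is unused.
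The output then has $f_i\ge-(4m+\frac32)/m\ge-5.5$, and is not $1$-optimal.

Choosing the construction with the larger bound proves the theorem.
\end{proof}

\end{document}
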